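\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\divi}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Line bundles of transcendental numerical dimension}
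\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 The numerical dimension of a pseudo-effective divisor $D$ measures the growth of
 $h^0(mD+A)$ in $m$, where $A$ is a fixed sufficiently ample divisor. We show that it can
 be irrational when $D$ is a Cartier divisor, and even when $D$ is the anticanonical
 divisor. In every dimension $\ge 9$ we construct smooth projective rational varieties
 $X$, carrying a simple normal crossing anticanonical divisor, for which $h^0(-mK_X+A)$
 lies between two constant multiples of $m^\gamma$ with $\gamma$ transcendental. The
 exponents obtained are dense in $[3,\infty)$. The construction starts from a blowup of a
 toric threefold whose spaces of sections are permuted by the Weyl group of a
 non-symmetrizable Cartan matrix.
\end{abstract}

\maketitle

\section*{Introduction}

In this paper we show that the numerical dimension of a line bundle need not be a rational
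number.

Let $X$ be a smooth complex projective variety and $D$ a pseudo-effective divisor on $X$.
Divisors have integer coefficients unless we say otherwise. By a theorem of Iitaka, if some
multiple of $D$ is effective, then $h^0(X,mD)$ grows like an integral power of $m$ along
sufficiently divisible $m$. The exponent is not a numerical invariant of $D$. To obtain
one, Nakayama \cite[Chapter~V]{Nak} considered instead the function $h^0(X,mD+A)$ for a
fixed ample divisor $A$. The invariants he derived from it are basic tools of the minimal
model program, where they enter the statement of the abundance conjecture.

We write $f\asymp g$ if $f/g$ lies between two positive constants. We say that a statement
holds for \emph{sufficiently ample} $A$ if there is a divisor $A_0$ such that it holds
whenever $H^0(X,A-A_0)\ne 0$.

\begin{definition} \label{d:nd}
 The divisor $D$ has \emph{numerical dimension} $\gamma\in\RR$ if, for every sufficiently
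 ample $A$, \[
   h^0(X,mD+A)\asymp m^\gamma \qquad\text{as } m\to\infty. \]
\end{definition}

In this situation Nakayama's invariants $\kappa_\sigma(D)$ and $\kappa_\sigma^+(D)$, which
are integers by definition, equal $\lfloor\gamma\rfloor$ and $\lceil\gamma\rceil$. The
numerical dimension exists and is an integer if $D$ is nef, or if $D=K_X$ and $X$ has a
minimal model, and for some time the same was expected in general (see \cite{Leh},
\cite{Eck}). Lesieutre \cite{Les} disproved this by finding an $\RR$-divisor of numerical
dimension $3/2$ on a Calabi--Yau threefold. Filip, Lesieutre and Tosatti \cite{FLT} then
found $\RR$-divisors for which the exponent oscillates, with an upper limit that can be
prescribed in an interval.

These examples are irrational boundary points of a pseudo-effective cone, and those of
\cite{FLT} are selected from a continuum of such points. They leave open the question of
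which exponents occur for line bundles, and in particular whether the exponent of a line
bundle is always rational. We show that it is not, and that the failure already occurs for
the anticanonical bundle of a log Calabi--Yau pair. We begin with two consequences of our
main theorem.

\begin{corollary} \label{c:trans}
 For every $N\ge 9$ there is a smooth projective rational variety $X$ of dimension $N$
 such that $|{-K_X}|$ contains a reduced simple normal crossing divisor, and $-K_X$ has
 transcendental numerical dimension $\gamma$. Moreover, for every ample divisor $A$, \[
   \vol(-K_X+tA)\asymp t^{N-\gamma} \qquad\text{for } 0<t\le 1. \]
\end{corollary}

\begin{corollary} \label{c:dense}
 The numerical dimensions of the anticanonical divisors of smooth projective rational
 varieties include a dense subset of\/ $[3,\infty)$. Those of ninefolds include a dense
 subset of\/ $[3,6]$.
\end{corollary}

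\begin{example}
 Let $\lambda\approx 4.403$ and $\mu\approx 0.316$ be the two positive roots of
 $x^3-4x^2-2x+1$. One of our ninefolds has $h^0(X,-mK_X+A)\asymp m^\gamma$ with \[
   \gamma=\frac{9\log(1/\mu)}{\log(\lambda/\mu)}\approx 3.94. \]
\end{example}

\begin{remark}
 Half-integral exponents for line bundles are much easier to obtain, using Cutkosky's
 projective bundles over abelian surfaces \cite{Cut}, and we claim no novelty for them;
 compare McCleerey \cite{McC}. For instance, let $F$ be a fiber and $P$ the Poincar\'e
 divisor on the square of an elliptic curve, and let $D$ be the tautological divisor of
 $\PP(\OO(F)\oplus\OO(F+P))$. Then $h^0(mD+A)$ is comparable to
 $\sum_{0\le j\le\sqrt m}(m-j^2)$, hence to $m^{3/2}$. We know of no earlier example of a
 $\QQ$-divisor with an irrational exponent.
\end{remark}

Both corollaries come from a general construction, whose input is a $\ZZ^3$-graded ring
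of sections with a symmetry of infinite order. Let $W$ be a smooth projective variety, let
$B,E_1,E_2,E_3$ be effective divisors on $W$, and let $U$ be the complement of $B$. For
$e=(e_1,e_2,e_3)\in\ZZ^3$ put $|e|=\max_k|e_k|$ and \[
  E(e):=e_1E_1+e_2E_2+e_3E_3, \qquad h(e):=\dim H^0(U,E(e)). \]

\begin{definition} \label{d:ss}
 The system $(W,B,E_1,E_2,E_3)$ is \emph{self-similar} with respect to a matrix
 $w\in\GL_3(\ZZ)$ if the following hold:
 \begin{enumerate}[(i)]
  \item $B+E_1+E_2+E_3$ is big, and there is a constant $C\ge 1$ such that
   $H^0(U,E(e))=H^0(W,E(e)+mB)$ whenever $m\ge C|e|$;
  \item the closed convex cone $\KK\subset\RR^3$ spanned by $\{e: h(e)\ne 0\}$ contains no
   line;
  \item $h(we)=h(e)$ for all $e$, and $w$ has real eigenvalues
   $\lambda_1,\lambda_2,\lambda_3$ with $\lambda_1>-\lambda_2>\lambda_3>0$.
 \end{enumerate}
 In this case we set \[
   \delta(w):=\frac{\log(1/\lambda_3)}{\log(\lambda_1/\lambda_3)}. \]
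\end{definition}

The eigenvector of $w$ for $\lambda_1$ spans a boundary ray of $\KK$, and near this ray
the function $h$ obeys a power law governed by $\delta(w)$. The ray is irrational, so it
contains no line bundle. We therefore place two copies of $\KK$ in $\RR^3$ in such a way
that they meet only along this ray, and realize their intersection by a single divisor on
a toric bundle over $W\times W$. This gives the following theorem, proved in
Section~\ref{s:ThmPf}.

\begin{theorem} \label{t:main}
 Suppose that $(W,B,E_1,E_2,E_3)$ is self-similar with respect to $w$. Put
 $N=2\dim W+3$ and $\gamma=N\delta(w)$. Then there are a Zariski locally trivial
 $(\PP^1)^3$-bundle $X$ over $W\times W$ and an effective divisor $\Delta$ on $X$ such
 that, for every sufficiently ample $A$, \[
   h^0(X,m\Delta+nA)\asymp m^{\gamma}n^{N-\gamma} \qquad\text{for all } m\ge n\ge 1. \]
 If $B$ is a reduced simple normal crossing anticanonical divisor, then so is $\Delta$.
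\end{theorem}

To apply the theorem we need self-similar systems with $\delta(w)$ irrational. They are
supplied by the next two propositions, whose proofs occupy Section~\ref{s:PropPf}.

\begin{proposition} \label{p:roots}
 Let $a\ne b$ be positive even integers, and let \[
   w_{a,b}:=\begin{pmatrix} a&1&0\\ b&0&1\\ -1&0&0\end{pmatrix}. \]
 \begin{enumerate}[\upshape (a)]
  \item The eigenvalues of $w_{a,b}$ are real, and can be numbered so that
   $\lambda_1>-\lambda_2>\lambda_3>0$.
  \item The number $\delta(w_{a,b})$ is transcendental.
  \item The numbers $\delta(w_{a,b})$ accumulate at every point of\/ $[1/3,2/3]$.
 \end{enumerate}
\end{proposition}

\begin{proposition} \label{p:three}
 Let $a\ne b$ be positive even integers. There is a system $(W,B,E_1,E_2,E_3)$,
 self-similar with respect to $w_{a,b}$, in which $W$ is a smooth projective rational
 threefold and $B$ is a reduced simple normal crossing anticanonical divisor.
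\end{proposition}

The corollaries are now quickly deduced. Theorem~\ref{t:main} and
Proposition~\ref{p:three} give a rational ninefold $X$ such that $-K_X$ has numerical
dimension $\gamma=9\delta(w_{a,b})$. Replacing $(m,n)$ by $(jm,jn)$ and letting
$j\to\infty$, we get $\vol(-mK_X+nA)\asymp m^\gamma n^{9-\gamma}$. By the homogeneity and
continuity of the volume, this is the estimate in Corollary~\ref{c:trans}. Passing from
$X$ to $X\times\PP^r$ raises both the dimension and the numerical dimension of $-K_X$ by
$r$, and does not change the order of vanishing of the volume. The remaining assertions
follow from Proposition~\ref{p:roots}.

\begin{remark}
 Several of the ideas we use come from earlier work. Lesieutre \cite{Les} estimates the
 sections of a divisor near the boundary of the pseudo-effective cone by moving it to the
 middle of the cone with a pseudo-automorphism, which expresses the exponent through a
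 ratio of logarithms of eigenvalues. The use of split projective bundles to let an
 integral divisor detect an irrational feature of a cone goes back to Cutkosky \cite{Cut}
 (see also \cite[Chapter~IV]{Nak}). Rational linear spaces that touch a cone only at
 irrational points appear in Scheiderer's work on sums of squares \cite{Sch}. Our
 threefolds are modeled on the description of cluster varieties as blowups of toric
 varieties by Gross, Hacking and Keel \cite{GHK}, and their symmetries are pairs of
 mutations, as in the Weyl group actions of \cite{MOT}.
\end{remark}

\begin{remark}
 In \cite{Les} and \cite{FLT} the symmetries preserve a nondegenerate quadratic form, so
 their extreme eigenvalues are inverse to each other. For such a symmetry the ratio
 $\delta$ equals $1/2$. The reflections acting on our threefolds are those of the Cartan
 matrix \[
   \begin{pmatrix} 2&-a&-b\\ -b&2&-a\\ -a&-b&2\end{pmatrix}, \]
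 which is not symmetrizable when $a\ne b$. Convex cones preserved by non-symmetrizable
 reflection groups were first studied by Kac and Vinberg \cite{KV}.
\end{remark}

We do not claim that nine is the smallest possible dimension. In particular, we do not
know whether a line bundle on a threefold can have irrational numerical dimension.

\section{The cone of a self-similar system} \label{s:cone}

This section contains the two facts about self-similar systems on which the proof of
Theorem~\ref{t:main} rests. The first gives the size of $h$ away from the boundary of
$\KK$, and the second locates $\KK$ relative to the eigenvectors of $w$.

\begin{notation}
 We fix a system $(W,B,E_1,E_2,E_3)$ which is self-similar with respect to $w$, and write
 $d=\dim W$ and $\one=(1,1,1)$. Since $|\det w|=1$, we have $\lambda_1>1>\lambda_3$. By
 Definition~\ref{d:ss}~(iii), $w\KK=\KK$. The divisors $E_k$ are effective, so $\KK$
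 contains the positive octant, and $\one$ is an interior point of $\KK$.
\end{notation}

\begin{lemma} \label{l:size}
 \begin{enumerate}[\upshape (a)]
  \item We have $h(e)=O\bigl((1+|e|)^d\bigr)$.
  \item Let $Q$ be a compact subset of the interior of $\KK$. There is a constant $c>0$
   such that $h(e)\ge cM^d$ for all sufficiently large real numbers $M$ and all
   $e\in MQ\cap\ZZ^3$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 (a) By Definition~\ref{d:ss}~(i), $h(e)\le h^0\bigl(W,m(B+E(\one))\bigr)$ for
 $m=\lceil C|e|\rceil$.

 (b) Multiplication by a nonzero section shows that
 \begin{equation} \label{e:mono}
  h(e+g)\ge h(e) \qquad\text{whenever } h(g)\ne 0.
 \end{equation}
 A convex set has the same interior as its closure. Hence, $Q$ being compact, there are
 finitely many vectors $g_i\in\ZZ^3$ with $h(g_i)\ne 0$ which span a cone containing $Q$
 in its interior. Choose $\eta>0$ such that this cone also contains $Q-\eta\one$. Given
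 $e\in MQ\cap\ZZ^3$, write $e=\eta M\one+\sum c_ig_i$ with real coefficients $c_i\ge 0$.
 The integral vector $e-\sum\lfloor c_i\rfloor g_i$ differs from $\eta M\one$ by a bounded
 amount, so for large $M$ its coordinates are at least $t:=\lfloor\eta M/2\rfloor$. By
 \eqref{e:mono}, \[
   h(e)\ge h(t\one)\ge h^0\bigl(W,t(B+E(\one))\bigr). \]
 The right-hand side is at least $cM^d$ because $B+E(\one)$ is big.
\end{proof}

\begin{lemma} \label{l:cone}
 There is a basis $v_1,v_2,v_3$ of\/ $\RR^3$ with $wv_i=\lambda_iv_i$ such that, if
 $\ell_1,\ell_2,\ell_3$ denotes the dual basis, then:
 \begin{enumerate}[\upshape (a)]
  \item $\ell_1$ and $\ell_3$ are nonnegative on $\KK$ and positive on its interior;
  \item $|e|=O\bigl(\ell_1(e)+\ell_3(e)\bigr)$ for $e\in\KK$;
  \item $sv_1+tv_3$ lies in the interior of $\KK$ for all $s,t>0$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 Start with any basis of eigenvectors. For $e\in\KK$, the vectors \[
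   \ell_1(e)v_1=\lim_{k\to\infty}\lambda_1^{-k}w^ke, \qquad
   \ell_3(e)v_3=\lim_{k\to\infty}\lambda_3^{k}w^{-k}e \]
 lie in $\KK$. As $\KK$ contains no line, neither $\ell_1$ nor $\ell_3$ changes sign on
 $\KK$. After adjusting the signs of $v_1$ and $v_3$ we obtain (a), and also
 $v_1,v_3\in\KK$.

 Suppose that $e\in\KK$ and $\ell_1(e)+\ell_3(e)=0$. Then $e$ is a multiple of $v_2$, so
 $\KK$ contains both $e$ and $we=\lambda_2e$. Since $\lambda_2<0$, this forces $e=0$. Thus
 $\ell_1+\ell_3$ is positive on the compact set $\{e\in\KK:|e|=1\}$, which proves (b).

 The vector $e'=w\one-\lambda_2\one$ lies in the interior of $\KK$, and $\ell_2(e')=0$.
 For small $\epsilon>0$, the difference $sv_1+tv_3-\epsilon e'$ is therefore a positive
 combination of $v_1$ and $v_3$, and so belongs to $\KK$. This proves (c).
\end{proof}

\section{Proof of Theorem~\ref{t:main}} \label{s:ThmPf}

\begin{proof}[Proof of Theorem~\ref{t:main}]
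 Let $Z=W\times W$, with projections $p_1$ and $p_2$. For $u\in\ZZ^3$ define \[
   L(u):=p_1^*E(u)+p_2^*E(wu-u). \]
 Let $\pi\colon X\to Z$ be the fiber product of the three bundles
 $\PP\bigl(\OO_Z\oplus\OO_Z(L(u))\bigr)$, where $u$ runs through the standard basis of
 $\ZZ^3$. Each of these bundles has two disjoint distinguished sections, and we let $S$ be
 the sum of the six resulting divisors on $X$. Then \[
   K_{X/Z}\sim -S, \qquad \pi_*\OO_X(mS)=\bigoplus_{|u|\le m}\OO_Z(L(u))
   \quad\text{for } m\ge 0. \]
 We set \[
   \Delta:=S+\pi^*(p_1^*B+p_2^*B), \qquad G:=\pi^*\bigl(p_1^*E(\one)+p_2^*E(\one)\bigr). \]
 The last assertion of the theorem is clear from these formulas. Writing
 $h_m(e)=h^0(W,E(e)+mB)$, we get from the projection and K\"unneth formulas
 \begin{equation} \label{e:sum}
  h^0(X,m\Delta+nG)=\sum_{|u|\le m}h_m(u+n\one)\,h_m(wu-u+n\one).
 \end{equation}
 Here $h_m(e)\le h(e)$, with equality when $|e|\le m/C$.

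 We estimate this sum after changing variables by a power of $w$. Given $m\ge n\ge 1$, let
 $k\ge 0$ be the integer such that \[
   (\lambda_1/\lambda_3)^k\le m/n<(\lambda_1/\lambda_3)^{k+1}, \]
 and put $M=n\lambda_3^{-k}\ge 1$ and $z=nw^{-k}\one$. In what follows, all implied
 constants are independent of $m$ and $n$. By the choice of $k$ and the definition of
 $\delta(w)$,
 \begin{equation} \label{e:M}
  \frac{\lambda_3}{\lambda_1}\,m<\lambda_1^kM\le m, \qquad
  M^N\asymp m^\gamma n^{N-\gamma}.
 \end{equation}
 The vector $z/M=\lambda_3^kw^{-k}\one$ depends only on $k$, and as $k\to\infty$ it
 converges to $tv_3$, where $t=\ell_3(\one)>0$. In particular $|z|=O(M)$. If we write
 $u=w^ky$ with $y\in\ZZ^3$, then the invariance of $h$ gives
 \begin{equation} \label{e:term}
  h(u+n\one)\,h(wu-u+n\one)=h(y+z)\,h(wy-y+z).
 \end{equation}

 We first bound \eqref{e:sum} from above. Suppose that $|u|\le m$ and that \eqref{e:term}
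 is nonzero, so that $y+z$ and $wy-y+z$ lie in $\KK$. Applying $\ell_3$ to the second of
 these vectors, we find \[
   (1-\lambda_3)\,\ell_3(y)\le\ell_3(z)=O(M). \]
 By \eqref{e:M} we also have $\ell_1(y)=\lambda_1^{-k}\ell_1(u)=O(M)$. Hence
 Lemma~\ref{l:cone}~(b), applied to $y+z$, shows that $|y|=O(M)$. There are thus $O(M^3)$
 nonzero terms in \eqref{e:sum}, and each of them is $O(M^{2d})$ by
 Lemma~\ref{l:size}~(a). Since $N=2d+3$, we conclude that
 \begin{equation} \label{e:upper}
  h^0(X,m\Delta+nG)=O(m^\gamma n^{N-\gamma}) \qquad\text{for } m\ge n\ge 1.
 \end{equation}

 For the lower bound, we choose a closed ball $Q_0\subset\RR^3$ of positive radius,
 centered at a point $\eta v_1$ with $\eta>0$, with the following two properties:
 \begin{enumerate}[(1)]
  \item $|w^jy|\le\lambda_1^j/2C$ and $|w^j(wy-y)|\le\lambda_1^j/2C$ for all $y\in Q_0$ and
   all $j\ge 0$;
  \item $Q_0+tv_3$ and $(w-1)Q_0+tv_3$ lie in the interior of $\KK$.
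 \end{enumerate}
 The matrices $\lambda_1^{-j}w^j$ are bounded, so (1) holds for any ball close enough to
 the origin. This determines how small $\eta$ must be. The centers $\eta v_1+tv_3$ and
 $(\lambda_1-1)\eta v_1+tv_3$ of the two sets in (2) are interior points of $\KK$ by
 Lemma~\ref{l:cone}~(c), so (2) holds once the radius is small. Let $Q$ be a compact
 neighborhood of these two sets in the interior of $\KK$.

 Now let $m\ge C_0n$, where $C_0\ge 2C$ is a sufficiently large integer. Then $k$ and $M$
 are large, and $z/M$ is close to $tv_3$. For each $y\in MQ_0\cap\ZZ^3$, the vectors $y+z$
 and $wy-y+z$ therefore lie in $MQ$, so \eqref{e:term} is at least $c^2M^{2d}$ by
 Lemma~\ref{l:size}~(b). By property (1) and \eqref{e:M}, the vector $u=w^ky$ satisfies \[
   |u|\le m/2C, \qquad |wu-u|\le m/2C. \]
 Since also $n\le m/2C$, the term of \eqref{e:sum} indexed by $u$ is equal to
 \eqref{e:term}. The ball $MQ_0$ contains $\asymp M^3$ lattice points, and so there is a
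 constant $c'>0$ with
 \begin{equation} \label{e:lower}
  h^0(X,m\Delta+nG)\ge c'\,m^\gamma n^{N-\gamma} \qquad\text{for } m\ge C_0n,\ n\ge 1.
 \end{equation}

 It remains to replace $G$ by a sufficiently ample divisor. Put $A_0=C_0\Delta+G$. Taking
 $m=C_0n$ in \eqref{e:lower} shows that $A_0$ is big. Let $A$ be a divisor with
 $H^0(X,A-A_0)\ne 0$. By Kodaira's lemma, $H^0(X,rA_0-A)\ne 0$ for some integer $r\ge 1$.
 Therefore \[
  h^0\bigl(X,(m+C_0n)\Delta+nG\bigr)\le h^0(X,m\Delta+nA)
   \le h^0\bigl(X,(m+C_0rn)\Delta+rnG\bigr). \]
 By \eqref{e:upper} and \eqref{e:lower}, both outer terms are
 $\asymp m^\gamma n^{N-\gamma}$ for $m\ge n\ge 1$.
\end{proof}

\begin{rmk}
 In our examples the Iitaka dimension of $\Delta$ is zero. Indeed, if $n=0$, a nonzero
 term of \eqref{e:sum} has $u\in\KK$ and $wu-u\in\KK$, which forces $\ell_3(u)=0$. The
 rational vectors annihilated by $\ell_3$ form a proper $w$-invariant subspace of $\QQ^3$.
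 We will see that the characteristic polynomial of $w_{a,b}$ is irreducible, so this
 subspace is zero. Hence $h^0(X,m\Delta)=1$ for all $m\ge 0$.
\end{rmk}

\section{Proof of Propositions~\ref{p:roots} and \ref{p:three}} \label{s:PropPf}

\begin{proof}[Proof of Proposition~\ref{p:roots}]
 (a) The characteristic polynomial of $w_{a,b}$ is \[
   \chi(x)=x^3-ax^2-bx+1. \]
 Since $\chi(0)>0>\chi(1)$, it has three real roots $\lambda_1>1>\lambda_3>0>\lambda_2$.
 For $x<0$ the sign of $\chi(x)$ is that of $x-\lambda_2$. From \[
   \chi(-\lambda_1)=2(1-a\lambda_1^2)<0, \qquad
   \chi(-\lambda_3)=2\lambda_3(b-\lambda_3^2)>0 \]
 we obtain $-\lambda_1<\lambda_2<-\lambda_3$.

 (b) Put $\theta=\log\lambda_3/\log\lambda_1<0$, so that
 $\delta(w_{a,b})=\theta/(\theta-1)$. By the Gelfond--Schneider theorem, a quotient of
 nonzero logarithms of algebraic numbers is rational or transcendental
 \cite[Chapter~2]{Bak}. So it is enough to show that $\theta$ is irrational. Suppose that
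 $\theta=p/q$, that is, $\lambda_3^q=\lambda_1^p$. As $\chi(1)\ne 0$ and
 $\chi(-1)=b-a\ne 0$, the polynomial $\chi$ is irreducible over $\QQ$. Its Galois group
 therefore contains the cycle
 $\lambda_1\mapsto\lambda_3\mapsto\lambda_2\mapsto\lambda_1$. Applying this cycle to the
 relation gives $\log|\lambda_2|=\theta\log\lambda_3$ and
 $\log\lambda_1=\theta\log|\lambda_2|$. Hence $\theta^3=1$, contradicting $\theta<0$.

 (c) We have $\chi(a)<0$, and $\chi(2a)>0$ if $b\le 2a^2$. In that case $a<\lambda_1<2a$.
 The number $1/\lambda_3$ is the largest root of $x^3-bx^2-ax+1$, so likewise
 $b<1/\lambda_3<2b$ if $a\le 2b^2$. Fix $s\in(1/2,2)$, and let $a\ne b$ tend to infinity
 through even integers with $\log b/\log a\to s$. Then $\delta(w_{a,b})\to s/(1+s)$, and
 these limits fill the interval $(1/3,2/3)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:three}]
 Let $T=(\CC^*)^3$ have coordinates $x_1,x_2,x_3$, with indices read modulo $3$, and
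 consider the characters \[
   u_k:=x_{k+1}^{\,a}x_{k+2}^{\,b}, \qquad k=1,2,3. \]

 \emph{The threefold.}
 Take the fan in $\RR^3$ cut out by the three coordinate planes and the three planes
 orthogonal to the $u_k$. It is projective, and it contains the six coordinate half-axes
 as rays. Pass to a smooth projective refinement, and then star-subdivide every
 two-dimensional cone spanned by two of these six rays. We obtain a smooth projective
 toric threefold $P$ on which each $u_k$ extends to a morphism $P\to\PP^1$. The six rays
 correspond to pairwise disjoint toric divisors $P_k^+$ and $P_k^-$, along which $x_k$ has
 a simple zero and a simple pole respectively. Put \[
   C_k^+:=P_k^+\cap\{u_k=1\}, \qquad C_k^-:=P_k^-\cap\{u_k=-1\}. \]
 The character $u_k$ is nonconstant on $P_k^\pm$. Its fibers over $\CC^*$ are permuted
 transitively by $T$, so by generic smoothness they are smooth and transverse to every
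 torus orbit. Hence the $C_k^\pm$ are disjoint smooth curves, possibly disconnected, which
 have normal crossings with the toric boundary. Their generic points lie in the open
 orbits of the $P_k^\pm$.

 Let $W$ be the blowup of $P$ along these six curves, let $E_k^\pm$ be the exceptional
 divisor over $C_k^\pm$, and let $B$ be the strict transform of the toric boundary. The
 centers have codimension two and the boundary has multiplicity one along them, so $B$ is
 an anticanonical divisor. It is reduced, with simple normal crossings. We take
 $E_k:=E_k^+$.

 The prime divisors of $U=W\setminus B$ are those which meet $T$, together with the
 components of the $E_k^\pm$. We identify them with valuations of $\CC(T)$. Fix $k$, and
 expand a Laurent polynomial $f\in\CC[T]$ as $f=\sum_if_ix_k^i$, where the $f_i$ are
 Laurent polynomials in the other two variables. For an integer $n$ and an irreducible
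 factor $g$ of the squarefree polynomial $1-u_k^2$, let $v_{g,n}$ be the valuation given
 by \[
   v_{g,n}(f)=\min_i\,(\ord_gf_i+ni). \]
 Near its generic points, $C_k^+$ is defined by the ideal $(x_k,1-u_k)$, and $C_k^-$ by
 $(x_k^{-1},1+u_k)$. So the components of $E_k^+$ are the $v_{g,1}$ with $g\mid 1-u_k$, and
 the components of $E_k^-$ are the $v_{g,-1}$ with $g\mid 1+u_k$. It follows that
 $H^0(U,E(e))$ consists of the $f\in\CC[T]$ such that, for all $k$ and $i$,
 \begin{equation} \label{e:div}
  (1-u_k)^{-e_k-i}\mid f_i \qquad\text{and}\qquad (1+u_k)^{i}\mid f_i.
 \end{equation}
 Here a condition with nonpositive exponent is empty.

 \emph{Conditions \textup{(i)} and \textup{(ii)}.}
 Let $f\ne 0$ satisfy \eqref{e:div}. Let $p_k$ and $q_k$ be the least and the greatest
 exponent of $x_k$ in $f$, and put $d_k=q_k-p_k$. Since $a$ and $b$ are even and distinct,
 one of them is at least $4$. Set $k'=k+1$ for all $k$ if $a\ge 4$, and $k'=k+2$ for all
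 $k$ otherwise. Then $x_{k'}$ has exponent at least $4$ in $u_k$. In a nonzero multiple of
 $(1\pm u_k)^n$ with $n\ge 0$, the extreme exponents of $x_{k'}$ therefore differ by at
 least $4n$. Applying this to $f_{p_k}$ and $f_{q_k}$, we get
 \begin{equation} \label{e:width}
  d_{k'}\ge 4(-e_k-p_k), \qquad d_{k'}\ge 4q_k.
 \end{equation}
 Adding these gives $d_{k'}\ge 2(d_k-e_k)$. Summing over $k$ and writing
 $s=e_1+e_2+e_3$, we find $d_1+d_2+d_3\le 2s$. In particular \[
   -2e_k\le d_{k'}\le 2s. \]
 Thus $\KK$ is contained in the cone defined by $e_k+s\ge 0$ for $k=1,2,3$. These three
 linear forms are independent, so (ii) holds.

 From \eqref{e:width} we also get $-e_k-s/2\le p_k\le q_k\le s/2$. So all exponents of $f$
 are $O(|e|)$, and $f$ has a pole of order $O(|e|)$ along each component of $B$. This
 gives the constant $C$ in (i). For $t\ge 0$, the monomials
 $x_1^{-n_1}x_2^{-n_2}x_3^{-n_3}$ with $0\le n_k\le t$ satisfy \eqref{e:div} for
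 $e=t\one$. Hence \[
   h^0\bigl(W,E(t\one)+\lceil Ct\rceil B\bigr)=h(t\one)\ge(t+1)^3, \]
 so $B+E(\one)$ is big. This proves (i).

 \emph{Condition \textup{(iii)}.}
 Consider the birational map \[
   \sigma\colon (x_1,x_2,x_3)\longmapsto(\rho x_1,x_2,x_3), \qquad
   \rho=\frac{1+u_1}{1-u_1}, \]
 noting that $\rho$ does not involve $x_1$. The homomorphism $(u_1,u_2,u_3)\colon T\to T$
 has determinant $a^3+b^3\ne 0$, so it is surjective. Hence there is a translation $\tau$
 of $T$ which changes the sign of $u_1$ and preserves $u_2$ and $u_3$. We claim that
 $\varphi=\tau\circ\sigma$ permutes the prime divisors of $U$. Let $G^\pm$ be the closure
 in $U$ of $\{u_1=\pm 1\}\subset T$. There are three kinds of divisors to consider.

 First, $\sigma$ and $\tau$ are automorphisms of $T\setminus\{u_1^2=1\}$, so $\varphi$
 permutes the prime divisors which meet this open set.

 Second, let $j\in\{2,3\}$, and let $O$ be the open orbit of $P_j^\pm$. On $O$ the
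 function $u_1$ is identically $0$ or identically $\infty$. Thus $\rho$ is a unit on the
 open neighborhood $(T\cup O)\setminus\{u_1^2=1\}$ of $O$ in $P$, and it restricts to the
 constant $\pm 1$ on $O$. So $\sigma$ is an automorphism of this neighborhood, and it acts
 on $O$ by $x_1\mapsto\pm x_1$. The exponent of $x_1$ in $u_j$ is even, so $\sigma$
 preserves $C_j^\pm\cap O$. The same is true of $\tau$. Hence $\varphi$ permutes the
 components of $E_j^+$, and also those of $E_j^-$.

 Third, the components of $G^\pm$ and $E_1^\pm$ are valuations $v_{g,n}$ formed with
 respect to $k=1$, as follows:
 \[
  \begin{array}{c|ccc}
      & n=-1 & n=0 & n=1\\ \hline
   g\mid 1-u_1 & & G^+ & E_1^+\\
   g\mid 1+u_1 & E_1^- & G^- &
  \end{array}
 \]
 The map $\sigma$ sends $v_{g,n}$ to $v_{g,\,n+\ord_g\rho}$. So it shifts the first row
 one step to the left and the second row one step to the right. The translation $\tau$
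 exchanges the two rows and preserves $n$. Therefore $\varphi$ exchanges $E_1^+$ with
 $G^-$, and $E_1^-$ with $G^+$. This proves the claim.

 It follows that $\varphi$ induces an isomorphism \[
   H^0(U,E(e))\cong H^0(U,e_1G^-+e_2E_2^++e_3E_3^+). \]
 On $U$ we have \[
   \divi(x_k)=E_k^+-E_k^-, \qquad \divi(1+u_1)=G^-+E_1^--aE_2^--bE_3^-, \]
 so that $G^-\sim -E_1^++aE_2^++bE_3^+$. Consequently \[
   h(e_1,e_2,e_3)=h(-e_1,\,e_2+ae_1,\,e_3+be_1). \]
 The conditions \eqref{e:div} are compatible with cyclic permutations of the variables, so
 $h$ is also invariant under cyclic permutations of its arguments. Hence \[
   h(e)=h(e_2+ae_1,\,e_3+be_1,\,-e_1)=h(w_{a,b}\,e). \]
 Together with Proposition~\ref{p:roots}~(a), this proves (iii).
\end{proof}

\begin{thebibliography}{MOT}

\bibitem[Bak]{Bak} A.~Baker, \emph{Transcendental number theory}, Cambridge University
 Press, 1975.

\bibitem[Cut]{Cut} S.~D. Cutkosky, \emph{Zariski decomposition of divisors on algebraic
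 varieties}, Duke Math. J. \textbf{53} (1986), 149--156.

\bibitem[Eck]{Eck} T.~Eckl, \emph{Numerical analogues of the Kodaira dimension and the
 abundance conjecture}, Manuscripta Math. \textbf{150} (2016), 337--356.

\bibitem[FLT]{FLT} S.~Filip, J.~Lesieutre and V.~Tosatti, \emph{The volume of a divisor and
 cusp excursions of geodesics in hyperbolic manifolds}, arXiv preprint, 2023.

\bibitem[GHK]{GHK} M.~Gross, P.~Hacking and S.~Keel, \emph{Birational geometry of cluster
 algebras}, Algebr. Geom. \textbf{2} (2015), 137--175.

\bibitem[KV]{KV} V.~G. Kac and \`E.~B. Vinberg, \emph{Quasi-homogeneous cones}, Mat.
 Zametki \textbf{1} (1967), 347--354.

\bibitem[Leh]{Leh} B.~Lehmann, \emph{Comparing numerical dimensions}, Algebra Number Theory
 \textbf{7} (2013), 1065--1100.

\bibitem[Les]{Les} J.~Lesieutre, \emph{Notions of numerical Iitaka dimension do not
 coincide}, J. Algebraic Geom. \textbf{31} (2022), 113--126.

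\bibitem[MOT]{MOT} T.~Masuda, N.~Okubo and T.~Tsuda, \emph{Birational Weyl group actions
 via mutation combinatorics in cluster algebras}, arXiv preprint, 2023.

\bibitem[McC]{McC} N.~McCleerey, \emph{Volume of perturbations of pseudoeffective classes},
 Pure Appl. Math. Q. \textbf{14} (2018), 607--616.

\bibitem[Nak]{Nak} N.~Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs
 \textbf{14}, Mathematical Society of Japan, 2004.

\bibitem[Sch]{Sch} C.~Scheiderer, \emph{Sums of squares of polynomials with rational
 coefficients}, J. Eur. Math. Soc. \textbf{18} (2016), 1495--1513.

\end{thebibliography}

\end{document}
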